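# The Crainic–Fernandes conjecture and a sharp criterion for stability of symplectic leaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Crainic and Fernandes proved that a compact symplectic leaf $S$ of a Poisson manifold $(M,\pi)$ is stable under $C^\ell$-small perturbations, $\ell>\frac12\dim S+1$, if $H^2_\pi(M,S)=0$. They conjectured that at least one nearby copy of $S$ survives as soon as the natural map $\Phi:H^2_{\pi,S}(M)\to H^2_\pi(M,S)$ vanishes. We prove this conjecture in a stronger form. The full $H^1_\pi(M,S)$-family of leaves survives, $C^1$-small perturbations are allowed in every dimension, and the result holds for Dirac structures. The condition $\Phi=0$ is equivalent to a uniform form of stability, and $C^1$ cannot be replaced by $C^\gamma$ with $\gamma<1$. For an arbitrary compact leaf, all obstructions to persistence lie in $\operatorname{im}\Phi$.

## 1. Introduction

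### 1.1 Setting

All structures are smooth. We equip $TM\oplus T^*M$ with the projection $\rho$ to $TM$ and with
$$\langle X+\alpha,Y+\beta\rangle=\alpha(Y)+\beta(X),\qquad [X+\alpha,Y+\beta]=[X,Y]+\mathcal L_X\beta-\iota_Yd\alpha .$$
A *Dirac structure* is a Lagrangian subbundle whose sections are closed under the bracket [Co]. It is a Lie algebroid. Each leaf carries a closed 2-form $\omega$, defined by requiring that $\alpha$ restrict to $-\iota_X\omega$ for all elements $X+\alpha$ of the structure. The graph of a Poisson structure is a Dirac structure. It is isomorphic to the cotangent algebroid, and its leaves are the symplectic leaves.

Fix a Dirac structure $L_0$ and a compact leaf $(S,\omega)$ of dimension $n$, with normal bundle $p:E\to S$. Let $(\mathcal C^\bullet,\delta)$ be the de Rham complex of the transitive Lie algebroid $L_0|_S$. It contains $\Omega^\bullet(S)$. Put
$$\overline{\mathcal C}=\mathcal C/\Omega(S),\qquad \mathcal K=H^1(\overline{\mathcal C}).$$
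Since $\overline{\mathcal C}^0=0$ and $\overline{\mathcal C}^1=\Gamma(E)$, the space $\mathcal K$ is a subspace of $\Gamma(E)$. There is an exact sequence of finite-dimensional spaces
$$\mathcal K\xrightarrow{\ \beta_1\ }H^2(S)\longrightarrow H^2(\mathcal C)\xrightarrow{\ \Phi\ }H^2(\overline{\mathcal C})\xrightarrow{\ \beta_2\ }H^3(S).\tag{1}$$
In the Poisson case, $H(\mathcal C)=H_{\pi,S}(M)$ and $H(\overline{\mathcal C})=H_\pi(M,S)$ are the restricted and relative Poisson cohomologies of [CF].

The leaf $S$ is *$C^\ell$-stable* if, for every neighbourhood $V$ of $S$, every sufficiently $C^\ell$-close structure has a leaf in $V$ diffeomorphic to $S$. In the Poisson case, *strongly stable* means the same with "symplectomorphic" in place of "diffeomorphic".

### 1.2 Previous results

To my knowledge, the best general criteria for leaves of positive dimension are those of Crainic and Fernandes [CF].

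* If $H^2_\pi(M,S)=0$, then $S$ is $C^\ell$-stable for $\ell>n/2+1$, with a family of leaves parametrized by $\mathcal K$.
* If $H^2_{\pi,S}(M)=0$, then $S$ is strongly $C^\ell$-stable for $\ell>n/2+1$.
* A compact leaf $S$ of a Lie algebroid $A$ with $H^1(A|_S;E)=0$ is $C^\ell$-stable for $\ell>n/2$.

For structures equal to their first-order model, they also obtained the necessary conditions $\Phi=0$ for stability and $H^2_{\pi,S}(M)=0$ for strong stability. They then made the following conjecture.

**Conjecture** ([CF, Introduction]). *If $\Phi=0$, every Poisson structure close enough to $\pi$ has at least one nearby symplectic leaf diffeomorphic to $S$.*

I know of no earlier proof. Singh [Si] and Singh–Zambon [SZ] extended the theory to Dirac structures and other bracket structures, for zero-dimensional leaves. Dufour and Wade [DW] treated higher-order singular points, with consequences that are local along a leaf. The normal form and rigidity theorems of [CM, Ma] have stronger conclusions, but their hypotheses imply $H^2_{\pi,S}(M)=0$. Stability in the $C^1$ topology is classical for foliations and group actions [Th, LR, St].

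### 1.3 New results

Identify $E$ with a tubular neighbourhood of $S$, choose a metric on $E$, and put $U_r=\{|y|<r\}$. Call a Lagrangian subbundle *horizontal* if it is transverse to $\ker dp\oplus(\ker dp)^\circ$. We will see that $L_0$ is horizontal near $S$. After rescaling, assume that it is horizontal on $\overline U_1$.

Horizontal Lagrangian subbundles are the sections of an affine bundle, so a difference $L-L_0$ is a section of a vector bundle. We measure it with fixed metrics and connections. A horizontal Dirac structure $L$ on $U_r$ is **$(\varepsilon,r)$-close** to $L_0$ if
$$0<r\le\varepsilon,\qquad \|L-L_0\|_{C^1(U_r)}\le\varepsilon,\qquad \|L-L_0\|_{C^0(S)}\le\varepsilon r .$$
If $L_0$ is the graph of $\pi$ and $\varepsilon$ is small, then $L$ is the graph of a Poisson structure $\theta$. The two norms are then comparable to the corresponding norms of $\theta-\pi$, uniformly in $r$.

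Let $B_r=\{k\in\mathcal K:\|k\|_\infty<r/2\}$.

**Theorem A.** *Let $S$ be any compact leaf of a Dirac structure $L_0$. There are constants $\varepsilon,a,C>0$ with the following property. For every $(\varepsilon,r)$-close Dirac structure $L$ there are smooth sections $s_k=s_k^L:S\to U_r$, for $k\in B_r$, and a smooth map*
$$\kappa_L:B_r\longrightarrow\operatorname{im}\Phi$$
*such that:*

1. *The map $(k,x)\mapsto s_k(x)$ is a smooth embedding $B_r\times S\to U_r$, and $\|s_0\|_\infty\le C\|L-L_0\|_{C^0(S)}$.*
2. *The graph of $s_k$ is a leaf of $L$ if and only if $\kappa_L(k)=0$.*
3. *Every section $S\to U_{ar}$ whose graph is a leaf of $L$ is one of the $s_k$.*
4. *If $L'$ is also $(\varepsilon,r)$-close, then*
$$\|s^L_k-s_k^{L'}\|_\infty+|\kappa_L(k)-\kappa_{L'}(k)|\le C\|L-L'\|_{C^0(U_r)}.$$

*In particular, if $\Phi=0$, then the graphs of all the $s_k$ are leaves of $L$.*

Call $S$ **uniformly stable** if there is $\varepsilon>0$ such that, for every $r\le\varepsilon$, every $(\varepsilon,r)$-close structure has a leaf diffeomorphic to $S$. Define **uniformly strongly stable** in the same way. These properties imply $C^1$-stability and strong $C^1$-stability, respectively. Indeed, given $V$, fix $r\le\varepsilon$ with $\overline U_r\subset V$, and note that a compact leaf of the restriction to $U_r$ is a leaf in $M$.

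**Theorem B.**

1. *A compact leaf of a Poisson or Dirac structure is uniformly stable if and only if $\Phi=0$. In particular, the Crainic–Fernandes conjecture holds in the $C^1$ topology.*
2. *A compact symplectic leaf of a Poisson structure is uniformly strongly stable if and only if $H^2_{\pi,S}(M)=0$.*

No linearizability is assumed in either direction. Theorem A also detects stable leaves with $\Phi\ne0$. The germ of $\kappa_{L_0}$ at $0$ does not depend on $r$, and it gives the following criterion.

**Corollary C.** *Suppose that $\mathcal K'\subset\mathcal K$ is a subspace of dimension $\operatorname{rank}\Phi$, and that $\kappa_{L_0}|_{\mathcal K'}$ has an isolated zero of nonzero local degree at $0$. Then $S$ is $C^1$-stable.*

The method also removes the dependence on the dimension from the Lie algebroid theorem.

**Theorem D.** *Let $S$ be a compact leaf of a Lie algebroid $A$ with $H^1(A|_S;E)=0$, where $E$ carries the Bott representation. Let $V$ be a neighbourhood of $S$. Every Lie algebroid structure with sufficiently $C^1$-close anchor and sufficiently $C^0$-close bracket coefficients has a smooth family of leaves in $V$, diffeomorphic to $S$ and parametrized by a ball in $H^0(A|_S;E)$.*

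Section 7 gives stable leaves to which none of the criteria of [CF] apply. It also shows that $C^1$ is optimal in the Hölder scale, and that the natural analogue of the conjecture for group actions is false.

### 1.4 Method

From [CF] we take the search for leaves among graphs and the linearization of the structure equation along a section. The structure equation goes back to Vorobjev [Vo] and Liu–Weinstein–Xu [LWX]; see also [CM]. The finite-dimensional reduction is of the usual Lyapunov–Schmidt–Kuranishi type.

The main new step is Lemma 4. The equation for a leaf lives in $\overline{\mathcal C}$, but we estimate its error by Hodge theory in $\mathcal C$. This uses the $\Omega^3(S)$-component of the structure equation, which is lost in the quotient. Since $\operatorname{im}\Phi=\ker\beta_2$, the map $\beta_2$ plays the role of Bloch's semiregularity map [Bl].

Throughout, $C$ denotes constants independent of $\varepsilon$, $r$ and $L$, and $\|\cdot\|_2$ is the $L^2$ norm on $S$. Repeated indices are summed.

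## 2. The structure equation

Let $W=T^*S\oplus E$, so that $p^*W=(\ker dp)^\circ\oplus\ker dp$.

Suppose that $X+\alpha\in L_0\cap p^*W$ at a point of $S$. Then $X$ is vertical and tangent to $S$, so $X=0$. By isotropy $\alpha$ annihilates $TS$. It also annihilates the fibre, so $\alpha=0$. Thus $L_0$ is horizontal near $S$.

Take coordinates $(x^i,y^a)$ with $y$ linear on the fibres. A capital index runs over both the $i$'s and the $a$'s. Put
$$(w^I)=(dx^i,\psi_a),\quad\text{where }\psi_a=\partial_{y^a},\qquad\quad (w_I)=(\partial_{x^i},dy^a).$$
Then $(w^I)$ is a frame of $W$ and $\langle w_I,w^J\rangle=\delta_I^J$. A horizontal Lagrangian subbundle $L$ has a unique frame
$$u_I=w_I+\Theta_{JI}(x,y)\,w^J,\qquad\Theta_{IJ}=-\Theta_{JI}.$$
Set $\Theta=\frac12\Theta_{IJ}w^Iw^J$, with products taken in $\wedge W$. Write $\Theta_0$ for the element attached to $L_0$. The element $\Theta$ depends on the coordinates, but $L-L_0=\Theta-\Theta_0$ is a global section of $p^*\wedge^2W$.

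Let $\partial_a=\partial/\partial y^a$ and $d_x=dx^i\wedge\partial/\partial x^i$ act on coefficients. Let $\iota^a$ be the odd derivation of $\wedge W$ with $\iota^a\psi_b=\delta^a_b$ and $\iota^adx^i=0$. Thus $\iota^a\Theta=\Theta_{aI}w^I$.

**Lemma 1.** *The subbundle $L$ is Dirac if and only if*
$$\mathcal M(\Theta):=d_x\Theta+(\iota^a\Theta)\,\partial_a\Theta=0.\tag{2}$$
*Moreover, $\Theta_0(x,0)=\omega$. The pairing identifies $\mathcal C$ with $\Gamma(\wedge W)$, and*
$$\delta=d_x+\lambda_a\iota^a,\qquad \lambda_a=(\partial_a\Theta_0)(x,0).\tag{3}$$

*Proof.* In coordinates, with vector fields differentiating components, the definition of the bracket gives
$$\langle[u,v],w\rangle=\langle\rho(u)v,w\rangle-\langle\rho(v)u,w\rangle+\langle\rho(w)u,v\rangle .\tag{4}$$
With $\rho_I=\rho(u_I)$, it follows that
$$\langle[u_I,u_J],u_K\rangle=-(\rho_I\Theta_{JK}+\rho_J\Theta_{KI}+\rho_K\Theta_{IJ}).$$
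So $L$ is Dirac if and only if $w^I\rho_I\Theta=0$. Since $w^I\rho_I=d_x+(\iota^a\Theta)\partial_a$, this is (2).

Since $S$ is a leaf of $L_0$, we have $\iota^a\Theta_0=0$ along $S$. Hence $\Theta_0(x,0)$ is a 2-form on $S$, and the formula for $u_i$ shows that it equals $\omega$.

The frame $(w^I)$ is dual to $(u_I)$. By (4), the structure functions of a Dirac structure $L$ are
$$\langle[u_I,u_J],w^K\rangle=-\rho(w^K)\Theta_{IJ}.$$
For $L_0|_S$ we therefore have $\delta f=df$ on functions, $\delta(dx^i)=0$, and $\delta\psi_a=\lambda_a$. This is (3). ∎

A bar will denote the class modulo $\wedge T^*S$. We identify $\overline{\mathcal C}^2$ with the sections of the orthogonal summand $(T^*S\otimes E)\oplus\wedge^2E$ of $\wedge^2W$.

For a section $s=s^a\psi_a$ with values in the domain of $L$, put
$$\Theta[s]=\Theta(x,s(x))-\psi_a\,ds^a,\qquad c(s)=\overline{\Theta[s]}.$$
The element $\psi_a\,ds^a$ represents the Lagrangian subspace spanned by the $\partial_{x^i}+(\partial s^a/\partial x^i)\partial_{y^a}$ and the $dy^a-ds^a$. This subspace is the sum of the tangent and conormal spaces of the graph of $s$. So $\Theta[s]$ is a difference of two horizontal Lagrangians, and it is a globally defined element of $\mathcal C^2$.

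Finally, put
$$N(x,y)=\Theta(x,y)-\omega-y^a\lambda_a .$$

**Lemma 2.** *For every horizontal Lagrangian subbundle $L$, the map $N$ is a globally defined fibre-preserving map to $\wedge^2W$. For every section $s$,*
$$\Theta[s]=\omega+\delta s+N\circ s,\tag{5}$$
$$\mathcal M(\Theta)\circ s=\delta\,\Theta[s]+(\partial_aN\circ s)\,\iota^a\Theta[s].\tag{6}$$
*If $L$ is Dirac, the graph of $s$ is a leaf if and only if $c(s)=0$. In that case $\Theta[s]$ is the pullback by $s$ of the 2-form of the leaf.*

*Proof.* By (3), $\delta s=-\psi_a\,ds^a+s^a\lambda_a$. This gives (5), which in turn shows that $N$ is globally defined. Next,
$$d_x\Theta[s]=(d_x\Theta)\circ s+ds^a\,(\partial_a\Theta\circ s),\qquad \iota^a\Theta[s]=(\iota^a\Theta)\circ s-ds^a .$$
Since $\partial_a\Theta$ is even, it follows that
$$\mathcal M(\Theta)\circ s=d_x\Theta[s]+(\partial_a\Theta\circ s)\,\iota^a\Theta[s].$$
Substituting $\partial_a\Theta=\lambda_a+\partial_aN$ gives (6).

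The coefficients of $\iota^a\Theta[s]$ are the values of $\rho_I(y^a-s^a)$ on the graph. So $c(s)=0$ if and only if $\rho(L)$ is tangent to the graph. Since $dp\circ\rho$ maps $L$ onto $TS$, this holds if and only if $\rho(L)$ equals the tangent space of the graph at each of its points. The graph is compact and connected, so this means that it is a leaf. In that case $L$ contains the elements $ds(X)-p^*\iota_X\Theta[s]$ for $X\in TS$, which identifies the 2-form. ∎

The same calculations apply to local sections, with "leaf" replaced by "open subset of a leaf".

## 3. Finite-dimensional reduction

We use three standard analytic facts on a compact manifold; see [Ta] for the first two and [Pa] for the third. Fix $\max(n,1)<q<\infty$.

**(F1)** Let $D:\Gamma(E)\to\Gamma(F)$ be a first-order differential operator with injective symbol. Its kernel is finite-dimensional. Let $\Pi$ be the $L^2$-projection onto it. Put $G=(D^*D)^{-1}D^*$, where $(D^*D)^{-1}$ is the Green operator. Then
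$$GD=1-\Pi,\qquad \Pi G=0,\qquad D^*DG=D^*.$$
The operator $G$ is pseudodifferential of order $-1$, so it is bounded $W^{m,q}\to W^{m+1,q}$ for all $m\ge0$. In particular, it is bounded on $C^0$, because $C^0\subset L^q$ and $W^{1,q}\subset C^0$.

**(F2)** In an elliptic complex of first-order operators $\delta$, for every smooth element $u$ there is a smooth cocycle $z$ with $\|u-z\|_2\le C\|\delta u\|_2$. One takes $u-z=\delta^*\Delta^{-1}\delta u$, where $\Delta^{-1}$ is the Green operator of the Laplacian.

**(F3)** Composition with a smooth fibre-preserving map is smooth on $C^0$ and on $W^{m,q}$ for $m\ge1$, on the open set of sections with values in its domain.

**Lemma 3.** *Let $D$ be as in (F1), and let $g\ge1$ bound the norm of $G$ on $C^0$. Let $Q:U_r\to F$ be smooth and fibre-preserving, with*
$$|Q(x,0)|\le\eta r,\qquad|\partial_yQ|\le\eta,\qquad g\eta\le\tfrac18 .$$
*For each $k\in\ker D$ with $\|k\|_\infty<r/2$, there is a unique smooth section $s_k:S\to U_r$ with*
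$$\Pi s_k=k,\qquad D^*(Ds_k+Q\circ s_k)=0.\tag{7}$$
*It has the following properties.*

* *The map $(k,x)\mapsto s_k(x)$ is smooth.*
* *In the sup norm, $k\mapsto s_k-k$ is bounded by $2g\eta r$ and is $2g\eta$-Lipschitz.*
* *$\|s_0\|_\infty\le2g\sup_S|Q|$.*
* *If $Q'$ satisfies the same hypotheses, then $\|s_k-s'_k\|_\infty\le2g\sup_{U_r}|Q-Q'|$.*

*Proof.* By (F1), $G$ and $D^*$ have the same kernel, and (7) is equivalent to
$$s=k-G(Q\circ s).\tag{8}$$
We have $|Q|\le2\eta r$ on $U_r$. So the right side of (8) maps the open $C^0$-ball of radius $r$ into the closed ball of radius $3r/4$. Its Lipschitz constant is at most $g\eta\le1/8$. Hence it has a unique fixed point $s_k$. The estimates follow from (8), and from subtracting two copies of (8).

By (F3) and the implicit function theorem, $k\mapsto s_k$ is smooth with values in $C^0$. By (8) and (F1), it is then smooth with values in $W^{1,q}$. Inductively, it is smooth with values in every $W^{m,q}$. So $s_k(x)$ is smooth in $(k,x)$. ∎

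Only the first fibre derivative of $Q$ has to be small. This is why the $C^1$ topology will suffice.

## 4. Proof of Theorem A

The complex $\mathcal C$ is elliptic, since its symbol is exterior multiplication by a nonzero element of $T^*S\subset W$.

Let $D:\Gamma(E)\to\overline{\mathcal C}^2$ be given by $Ds=\overline{\delta s}$, so that $\ker D=\mathcal K$. By (3), the $T^*S\otimes E$-component of $D$ is a linear connection. Hence $D$ has injective symbol, and a nonzero element of $\mathcal K$ vanishes nowhere. By compactness there is $b>0$ with
$$|k(x)|\ge b\|k\|_\infty\qquad(k\in\mathcal K,\ x\in S).\tag{9}$$

Let $L$ be $(\varepsilon,r)$-close to $L_0$. We have $N=(L-L_0)+N_0$, where $N_0=\Theta_0-\omega-y^a\lambda_a$ vanishes along $S$ together with its first derivatives. Therefore
$$|N(x,0)|\le\eta r,\qquad|\partial_yN|\le\eta\ \text{ on }U_r,\qquad\text{with }\eta=C\varepsilon .\tag{10}$$
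For small $\varepsilon$, apply Lemma 3 with $Q=\overline N$. By (5), $c(s)=Ds+\overline N\circ s$. We obtain sections $s_k$, for $k\in B_r$, with
$$D^*c(s_k)=0 .$$

Let $\overline Z\subset\overline{\mathcal C}^2$ be the image of the space of 2-cocycles of $\mathcal C$. Then
$$D\Gamma(E)\subset\overline Z,\qquad \overline Z/D\Gamma(E)=\operatorname{im}\Phi.$$
Writing $u=DGu+(u-DGu)$ gives an $L^2$-orthogonal decomposition
$$\overline Z=D\Gamma(E)\oplus\mathcal O,\qquad\mathcal O=\overline Z\cap\ker D^*\cong\operatorname{im}\Phi .$$
Let $\Pi_{\mathcal O}$ be the $L^2$-projection onto the finite-dimensional space $\mathcal O$. Define
$$\kappa_L(k)=\Pi_{\mathcal O}\,c(s_k)=\Pi_{\mathcal O}(\overline N\circ s_k).\tag{11}$$

**Lemma 4.** *If $\varepsilon$ is small enough, then every smooth section $s:S\to U_r$ with $c(s)\perp\overline Z$ satisfies $c(s)=0$.*

*Proof.* Since $L$ is Dirac, the left side of (6) vanishes. Since $\iota^a$ annihilates $\Omega(S)$, we have $\iota^a\Theta[s]=\iota^ac(s)$. So (6) and (10) give the pointwise bound
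$$|\delta\,\Theta[s]|\le C\eta\,|c(s)| .$$
Here the left side is the full differential in $\mathcal C$, while the right side involves only the class in $\overline{\mathcal C}$.

By (F2) there is a cocycle $z\in\mathcal C^2$ with $\|\Theta[s]-z\|_2\le C\eta\|c(s)\|_2$. By hypothesis $c(s)\perp\bar z$. Therefore
$$\|c(s)\|_2\le\|c(s)-\bar z\|_2\le\|\Theta[s]-z\|_2\le C\eta\,\|c(s)\|_2 .$$
If $C\eta<1$, then $c(s)=0$. ∎

We now verify the four assertions of the theorem.

**(1)** By Lemma 3 and (9),
$$|s_k(x)-s_{k'}(x)|\ge(b-2g\eta)\|k-k'\|_\infty.$$
When $2g\eta<b$, the smooth map $(k,x)\mapsto s_k(x)$, which covers the identity of $S$, is thus an injective immersion with continuous inverse. The bound on $s_0$ follows from Lemma 3, since $N=L-L_0$ along $S$.

**(2)** If the graph of $s_k$ is a leaf, then $c(s_k)=0$, so $\kappa_L(k)=0$. Conversely, suppose that $\kappa_L(k)=0$. Then $c(s_k)$ is orthogonal both to $\mathcal O$ and to $D\Gamma(E)$, hence to $\overline Z$. By Lemmas 4 and 2, the graph is a leaf.

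**(3)** Choose $0<a<1$ with $a\|\Pi\|_{C^0\to C^0}<1/2$. Suppose that the graph of $s:S\to U_{ar}$ is a leaf. Then $k=\Pi s$ lies in $B_r$ and $s$ solves (7). So $s=s_k$.

**(4)** This follows from Lemma 3, (10) and (11), because $N-N'=L-L'$. ∎

**Proof of Corollary C.** The uniqueness in Lemma 3 shows that the germ of $\kappa_{L_0}$ is independent of $r$. If $\Phi=0$, Theorem A already gives the conclusion, so assume $\Phi\neq0$.

Given $V$, fix $r\le\varepsilon$ with $\overline U_r\subset V$. Choose a closed ball $B'\subset B_r\cap\mathcal K'$ around $0$ containing no other zero of $\kappa_{L_0}$. If $L$ is sufficiently $C^1$-close to $L_0$, then part (4) gives $|\kappa_L-\kappa_{L_0}|<|\kappa_{L_0}|$ on $\partial B'$. By homotopy invariance of the degree, $\kappa_L$ has a zero in $B'$. Part (2) gives the leaf. ∎

## 5. Proof of Theorem B

### Sufficiency

If $\Phi=0$, Theorem A gives uniform stability.

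Now let $L_0$ be Poisson and suppose that $H^2(\mathcal C)=0$. By (1), $\Phi=0$ and $\beta_1$ is onto. So the graph of every $s_k$ is a symplectic leaf, with pulled-back form $\omega_k=\Theta[s_k]$.

Let $h:\wedge^2W\to\wedge^2T^*S$ be the projection. The operator $\sigma(s)=h(\delta s)=s^ah(\lambda_a)$ has order zero. For $k\in\mathcal K$, the form $\sigma(k)=\delta k$ is closed and represents $\beta_1(k)$. By (5),
$$\omega_k-\omega=\sigma(k)+e(k),\qquad e(k)=\sigma(s_k-k)+h(N\circ s_k).$$
The form $e(k)$ is closed. By Lemma 3 and (10), in the sup norm $e$ is bounded by $C\varepsilon r$ and is $C\varepsilon$-Lipschitz. The same bounds hold for its cohomology class. Put
$$P(k)=[\omega_k-\omega]=\beta_1(k)+[e(k)]\in H^2(S).$$

Let $T$ be a linear right inverse of $\beta_1$. For small $\varepsilon$, the map $k\mapsto-T[e(k)]$ is a contraction of the ball $\|k\|_\infty\le r/4$ into itself. Its fixed point is a zero of $P$. For small $\varepsilon$ the map $P$ is also a submersion, so $P^{-1}(0)$ is a nonempty manifold of dimension $\dim\ker\beta_1$.

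For $k\in P^{-1}(0)$, the forms $\omega_k$ and $\omega$ are cohomologous, and $\|\omega_k-\omega\|_\infty\le Cr\le C\varepsilon$. So the segment between them consists of cohomologous symplectic forms. By Moser's theorem [Mo], $(S,\omega_k)$ and $(S,\omega)$ are symplectomorphic.

### Necessity

We use the affine perturbations of the first-order model introduced in [CF]. We must allow for leaves that cover $S$ several times, and for arbitrary symplectomorphisms.

For a cocycle $z\in\mathcal C^2$, let $L^z=L_0+z-N_0$. Its map $N$ is $N(x,y)=z(x)$. By (5) and (6),
$$\mathcal M(\Theta)\circ s=\delta(\omega+\delta s+z)=0$$
for every $s$, so $L^z$ is Dirac. Moreover,
$$\|L^z-L_0\|_{C^1(U_r)}\le C(r+\|z\|_{C^1}),\qquad\|L^z-L_0\|_{C^0(S)}=\|z\|_\infty .$$
Given $z$ and $\varepsilon$, we can therefore choose $r$ so that $L^{tz}$ is $(\varepsilon,r)$-close to $L_0$ for all sufficiently small $t$.

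Suppose that $L^z$ has a compact $n$-dimensional leaf $(S',\omega')$. Since $dp\circ\rho$ is onto, $p:S'\to S$ is a covering of some finite degree $m$. Locally $S'$ is a union of graphs $s_1,\dots,s_m$, and Lemma 2 gives
$$\omega+\delta s_j+z=s_j^*\omega'.$$
The average $\hat s=\frac1m\sum_j s_j$ is a global section of $E$, and
$$z+\delta\hat s=\tfrac1m\,p_!\,\omega'-\omega,\tag{12}$$
where the transfer $p_!\omega'=\sum_js_j^*\omega'$ is a closed 2-form on $S$. Hence $\Phi[z]=0$.

If $\Phi\neq0$, choose $z$ with $\Phi[z]\ne0$. Then no $L^{tz}$ with $t\ne0$ has a leaf diffeomorphic to $S$, so $S$ is not uniformly stable.

Now suppose in addition that there is a symplectomorphism $\phi:S\to S'$. Then $[p_!\omega']=(p\phi)_![\omega]$. The transfer of a finite covering is defined on integral cohomology, so $(p\phi)_!$ preserves the integral lattice in $H^2(S;\mathbb R)$. There are only countably many such linear maps. By (12), $[z]$ lies in a fixed countable subset of $H^2(\mathcal C)$.

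If $H^2(\mathcal C)\ne0$, choose $[z]\neq0$. There are arbitrarily small $t$ for which $t[z]$ lies outside this countable set. So $S$ is not uniformly strongly stable. ∎

## 6. Proof of Theorem D

Near $S$, identify the vector bundle $A$ with $p^*A_S$, where $A_S=A|_S$. Let $\rho_S:A_S\to TS$ be the original anchor, and choose a right inverse $\tau$ of $\rho_S$.

**Normalization.** For a structure with anchor $\rho$, put
$$\varphi=1+\tau(dp\circ\rho-\rho_S)\in\operatorname{End}A .$$
Then $\rho_S\varphi=dp\circ\rho$. For the original structure $\varphi=1$ along $S$. So $\varphi$ is invertible on a fixed tube for all nearby structures.

Transporting each structure by its $\varphi$, we may assume that $dp\circ\rho=\rho_S$. The new bracket coefficients involve only first derivatives of $\varphi$, so this operation is continuous in the topology of the theorem. It does not change the original $A_S$ or its Bott representation.

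**The equation for a leaf.** In a local frame $e_I$ of $A_S$, write
$$\rho(e_I)=X_I+b^a_I(x,y)\,\partial_a,\qquad[e_I,e_J]=f_{IJ}^K(x,y)\,e_K,\qquad X_I=\rho_S(e_I).$$
Let $\mathring b$ and $\mathring f$ be the coefficients of the original structure. Let $\delta$ now denote the differential of the elliptic complex $\Gamma(\wedge^\bullet A_S^*\otimes E)$. On sections of $E$ it is the Bott connection
$$(\delta s)^a_I=X_Is^a-s^b\,\partial_b\mathring b^a_I(x,0).$$

The graph of $s$ is a leaf if and only if the element $c(s)\in\Gamma(A_S^*\otimes E)$ with components
$$c^a_I=\big(\rho(e_I)(y^a-s^a)\big)\circ s=b^a_I(x,s)-X_Is^a$$
vanishes. We have $c(s)=-\delta s+Q\circ s$, where $Q=b-y^b\partial_b\mathring b(x,0)$.

For any function $u$,
$$(\rho(e_I)u)\circ s=X_I(u\circ s)+c^b_I\,(\partial_bu)\circ s.$$
Apply the identity $[\rho(e_I),\rho(e_J)]=f^K_{IJ}\rho(e_K)$ to $y^a-s^a$ and restrict to the graph. This gives
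$$X_Ic^a_J-X_Jc^a_I+c^b_I\,\partial_bb^a_J-c^b_J\,\partial_bb^a_I-f^K_{IJ}c^a_K=0,\tag{13}$$
with coefficients evaluated at $(x,s(x))$. If we replace these coefficients by $\partial_b\mathring b(x,0)$ and $\mathring f(x,0)$, the left side becomes $(\delta c)^a_{IJ}$.

**Conclusion.** Fix a small $\eta>0$. Choose $r$ small with $\overline U_r\subset V$, and then take the structure close enough to the original one. Then $Q$ satisfies the hypotheses of Lemma 3 with $D=-\delta$. Also, (13) gives $|\delta c(s)|\le\eta|c(s)|$ for every smooth $s:S\to U_r$.

The sections $s_k$ of Lemma 3 satisfy $c(s_k)\perp\delta\Gamma(E)$. Since $H^1(A_S;E)=0$, the element $c(s_k)$ is orthogonal to all cocycles. By (F2),
$$\|c(s_k)\|_2\le C\|\delta c(s_k)\|_2\le C\eta\|c(s_k)\|_2 .$$
For $C\eta<1$ we get $c(s_k)=0$ for every $k$ in a ball of $\ker D=H^0(A_S;E)$. ∎

## 7. Examples and sharpness

On $S\times\mathbb R$, write $\Theta=F_t+\psi\,\alpha_t$, with $F_t\in\Omega^2(S)$ and $\alpha_t\in\Omega^1(S)$. Equation (2) becomes
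$$d\alpha_t+\alpha_t\wedge\partial_t\alpha_t=0,\qquad dF_t+\alpha_t\wedge\partial_tF_t=0.\tag{14}$$
This describes the foliation $dt=\alpha_t$ with leafwise 2-form $F_t$. It is Poisson where $F_t$ is nondegenerate.

Suppose that $\alpha_t=O(t^2)$, and put $\sigma=\partial_tF_t|_{t=0}$. Then $\delta\psi=\sigma$, so (1) gives
$$\mathcal K=\mathbb R,\qquad H^2(\overline{\mathcal C})=H^1(S),\qquad\operatorname{im}\Phi=\ker\big([\sigma]\wedge:H^1(S)\to H^3(S)\big).\tag{15}$$

### 7.1 Stable leaves not covered by the earlier criteria

Let $(S,\omega)$ be a compact connected Kähler manifold of complex dimension at least two. Take $\alpha_t=0$ and $F_t=(1+t)\omega$ for $|t|<1$. By the hard Lefschetz theorem and (15), $\Phi=0$. So every $C^1$-close Poisson structure has a one-parameter family of leaves diffeomorphic to $S$, which fill an open set.

For $S=T^4$, the three groups in the criteria of [CF] are all nonzero:
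$$H^2_\pi(M,S)=\mathbb R^4,\qquad H^2_{\pi,S}(M)=\mathbb R^5,\qquad H^1(T^*_SM;E)=\mathbb R^4.$$

For singular examples, take the product with $(\mathfrak g^*,0)$, where $\mathfrak g$ is semisimple. By the Künneth formula and Whitehead's lemmas, $H^2(S)\to H^2(\mathcal C)$ remains onto. So $\Phi$ still vanishes.

### 7.2 A stable leaf with $\Phi\neq0$

Let $S$ be the Kodaira–Thurston nilmanifold. It has an invariant coframe $e^1,\dots,e^4$ with $de^3=e^1e^2$ and the other three forms closed. Take
$$F_t=(1+t)\,e^1e^3+e^2e^4,\qquad\alpha_t=t^3e^1,\qquad |t|<1.$$
Then (14) holds and $\sigma=e^1e^3$.

The space $H^1(S)$ has basis $[e^1],[e^2],[e^4]$. We have $\sigma e^1=0$. The classes of $\sigma e^2$ and $\sigma e^4$ are independent, as one sees by pairing with $e^4$ and $e^2$. So $\operatorname{im}\Phi=\mathbb R[e^1]$.

The form $e^1$ is coclosed for the invariant metric. Hence the constant sections $s_k=k$ solve (7), and $\kappa_{L_0}(k)=k^3\,\psi e^1$. By Corollary C, the leaf $S$ is $C^1$-stable. By Theorem B, it is not uniformly stable.

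### 7.3 The $C^1$ topology is optimal

**Proposition 5.** *There are a compact symplectic leaf with $H^2_\pi(M,S)=0$ and Poisson structures $\theta_\tau$ without compact leaves such that $\theta_\tau\to\pi$ in $C^\gamma$ for every $\gamma<1$. The $\theta_\tau$ are bounded in $C^1$.*

*Proof.* We adapt an example of Thurston [Th]. The contractible group $\widetilde G=\widetilde{PSL_2(\mathbb R)}$ acts on $\mathbb R$, the universal cover of $\mathbb{RP}^1$. Its central generator $\zeta$ acts by $t\mapsto t+1$.

Let $\Gamma\subset\widetilde G$ be the preimage of the $(2,3,7)$ triangle group. It is finitely presented. It is generated by elements $u,v,w$ with $u^2=v^3=w^7=\zeta$ and $uvw\in\zeta^{\mathbb Z}$. Since $\frac12+\frac13+\frac17\notin\mathbb Z$, we have $\operatorname{Hom}(\Gamma,\mathbb R)=0$.

Every finitely presented group is the fundamental group of a closed symplectic 4-manifold [Go]. Choose such a manifold $(S,\omega)$ with $\pi_1(S)=\Gamma$. Let $\pi$ be the product structure on $M=S\times\mathbb R$. By (15), $H^2_\pi(M,S)=H^1(S)=0$.

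The flat principal $\widetilde G$-bundle defined by $\Gamma\subset\widetilde G$ is smoothly trivial, because $\widetilde G$ is contractible. The associated bundle with fibre $\mathbb R$ therefore gives a foliation $dt=\alpha_t$ of $S\times\mathbb R$, with $\alpha_{t+1}=\alpha_t$. It has no compact leaf, since every $\Gamma$-orbit is unbounded.

For $\tau>0$, let $\theta_\tau$ have the rescaled foliation $dt=\tau\alpha_{t/\tau}$ and leafwise form $F_t=\omega$. It has no compact leaf. The coefficients of $\theta_\tau-\pi$ are linear in $\tau\alpha_{t/\tau}$. They are thus $O(\tau)$ in $C^0$ and $O(1)$ in $C^1$, hence $O(\tau^{1-\gamma})$ in $C^\gamma$. ∎

### 7.4 The analogue for group actions fails

Let $O$ be a compact orbit of a Lie group action, with stabilizer $H$ at $o\in O$. Stowe [St] proved that $O$ is stable if $H^1(H,T_oM/T_oO)=0$. The natural counterpart of $\Phi$ is the map in continuous cohomology
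$$\Psi:H^1(H,T_oM)\to H^1(H,T_oM/T_oO).$$
Crainic and Fernandes report that Stowe made a conjecture similar to theirs. I have not checked his exact formulation and claim only the following.

**Proposition 6.** *There is an action of a 1-connected nilpotent Lie group, with a compact orbit satisfying $\Psi=0$, which is a limit in the compact-open $C^\infty$ topology of actions without compact orbits.*

*Proof.* **The actions.** Let $G$ be the 1-connected group whose Lie algebra has basis $X,Y,Z,R,X',Y',Z'$ and nonzero brackets
$$[X,Y]=Z,\qquad[X,Y']=[X',Y]=Z'.$$
Let $G_1=\exp\langle X,Y,Z\rangle$ be the Heisenberg subgroup, with the lattice $\Lambda$ generated by $\exp X$ and $\exp Y$. Let $\mathsf x,\mathsf y,\mathsf z$ be the vector fields on $\Lambda\backslash G_1$ induced by the left-invariant fields $X,Y,Z$. Put
$$M=\Lambda\backslash G_1\times(\mathbb R/\mathbb Z)_w\times\mathbb R_t .$$

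For $\lambda\in\mathbb R$, send $X,Y,Z,R$ to $\mathsf x,\mathsf y,\mathsf z,\partial_w$, and send
$$X'\mapsto\lambda\mathsf x+t\,\mathsf z,\qquad Y'\mapsto\lambda\mathsf y+t\,\partial_w+\lambda^2\partial_t,\qquad Z'\mapsto\lambda\mathsf z .$$
The images of $X'$ and $Y'$ have bracket $\lambda^2\mathsf z-\lambda^2\mathsf z=0$, and the other relations are immediate. So this is a Lie algebra homomorphism. All fields in its image are complete, since their $\partial_t$-components are constant.

We obtain actions of $G$, depending smoothly on $\lambda$, in which $\exp(-\xi)$ acts by the time-one flow of the image of $\xi$. For $\lambda\ne0$ the action is transitive, so it has no compact orbit. For $\lambda=0$, the set $O=\{t=0\}$ is a compact orbit.

**The vanishing of $\Psi$.** Take $\lambda=0$ and $o=(\Lambda,0,0)$. Put
$$a=\exp(-X),\quad b=\exp(-Y),\quad e=\exp(-R),\quad a'=\exp(-X'),\quad b'=\exp(-Y').$$
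The stabilizer $H$ is generated by $a,b,e$ and the vector group $G_2=\exp\langle X',Y',Z'\rangle$. An element $h\in H$ acts on $(w,t)$ by $(w+\mu(h)t,\,t)$. Here $\mu$ is a homomorphism with $\mu(b')=1$ that vanishes on $a,b,e,a'$.

Let $f:H\to T_oM$ be a continuous cocycle, and put $f_t=dt\circ f$ and $f_w=dw\circ f$. It suffices to show that the homomorphism $f_t$ is zero.

Since $a'$ and $b'$ commute, $(a'-1)f(b')=(b'-1)f(a')$. This says that $f_t(b')\,\mathsf z=f_t(a')\,\partial_w$. Hence $f_t(a')=f_t(b')=0$.

The cocycle identity gives $f_w(gh)=f_w(g)+f_w(h)+\mu(g)f_t(h)$. For commutators it follows that
$$f_w([g,h])=\mu(g)f_t(h)-\mu(h)f_t(g).$$
Since $b'$ commutes with $b$ and $e$, we get $f_t(b)=f_t(e)=0$. Since $[a,b']=\exp Z'=[a',b]$, we get $f_t(a)=0$.

Finally, $f_t$ vanishes on the commutator $\exp Z'$. It is linear on $G_2$ by continuity, so it vanishes on $G_2$. Thus $f_t=0$, and $\Psi=0$. ∎
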